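\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ss}{\mathrm{SS}}
\newcommand{\muh}{\mu\mathrm{hom}}
\newcommand{\md}{\text{-mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

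\begin{document}

\title[The symplectic blob algebra and quantum Langlands]
{The symplectic blob algebra and the quantum Langlands correspondence for $PGL_2$ on a punctured curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{symplectic blob algebra} belongs to the Kauffman bracket skein theory of a sphere with three punctures. We prove that, on any compact Riemann surface with at least one puncture, modules over the skein category are the same as twisted perverse sheaves with nilpotent singular support on the stack of parabolic $PGL_2$-bundles. This is the tamely ramified quantum Betti Langlands correspondence for $PGL_2$, at the level of abelian categories. It holds over every field, and includes roots of unity and resonant boundary parameters. We assume only that the loop weight is non-zero and that no boundary eigenvalue is $\pm1$. For three punctures on the sphere we identify cell modules with standard sheaves, and simple modules with intersection cohomology sheaves.
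\end{abstract}

\maketitle

\section*{Introduction}

The \emph{symplectic blob algebra} $b_n^x$ \cite{GMP1} extends the Temperley--Lieb algebra by two boundary generators. King, Martin and Parker \cite{KMP} describe its blocks over $\C$ by reflections in a plane. They observe that many diagram algebras have a linkage principle of this Lie-theoretic kind, and that no uniform explanation is known. Bowman, Daugherty, De Visscher, Muth and Poulain d'Andecy \cite{BDDMP} have since graded $b_n^x$ and conjectured an algorithm for its decomposition numbers. They note that the problem lies outside classical Kazhdan--Lusztig theory.

We find the geometry that governs this algebra, and we do so for any number of boundaries and in any genus. Let $X$ be a compact Riemann surface with marked points $x_1,\dots,x_r$, where $r\ge1$. Let $\Sk$ be the Kauffman bracket skein category of the punctured surface over a field $\kk$. It has a bulk parameter $A$, and the loop around $x_j$ is given the value $-\la_j-\la_j^{-1}$. Let $\Bun$ be the stack of $\PP^1$-bundles on $X$ with a point chosen in the fibre over each $x_j$. Our main result, Theorem~\ref{thm:main}, says that if $A^2+A^{-2}\neq0$ and all $\la_j^2\ne1$, then
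\[
\Sk\md\ \simeq\
\left\{\begin{array}{c}\text{perverse sheaves on $\Bun$ with nilpotent singular support,}\\
\text{twisted by }(-A,\la_1,\dots,\la_r)\end{array}\right\}.
\]
For the excluded parameters we describe a Serre quotient on each sufficiently large bounded part of $\Bun$.

For three points on the sphere, Theorem~\ref{thm:blob} makes the dictionary explicit. The cell label $(m,\ee_1,\ee_2)$ of \cite{KMP} names the $m$-th Hirzebruch surface with two marked points. The block equations of \cite{KMP} express the condition that an orbit carries a twisted local system. Decomposition numbers are multiplicities of intersection cohomology sheaves in standard sheaves.

An equivalence of the displayed kind is predicted by the ramified and quantum variants of the Betti Langlands conjecture of Ben-Zvi and Nadler \cite{BN}. Its spectral side is the factorisation homology of \cite{BBJ}, which is related to skein categories in \cite{Cooke}. The unramified classical correspondence is proved in \cite{GR}. For the unramified quantum correspondence, Bogdanova \cite{Bog} constructs the Betti functor, and the preprint \cite{OAI} gives the de Rham equivalence at irrational level. With tame ramification, the closest work is that of Nadler and Yun \cite{NY}. They prove a derived equivalence for three points on the sphere, without twisting and in characteristic zero. Eigensheaves for four points are constructed in \cite{Bos}. These results do not cover the twisted, ramified case, which is the one needed for $b^x_n$.

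Our theorem concerns abelian categories of constructible sheaves. We do not prove a derived equivalence or compatibility with Hecke functors, and we do not address the algorithm of \cite{BDDMP}.

The functor is Drinfeld's construction \cite{Dr}, in Laumon's Fourier form \cite{Lau1}, read backwards. Stoyanovsky \cite{St} proposed such transforms for the quantum correspondence. The coordinates of \S\ref{sec:charts} are Sklyanin's separated variables (cf.\ \cite{Fr}). The view of Whittaker coefficients as microlocal stalks comes from \cite{NT,FR}. Our task is to determine the image of the functor. We show that its local relations are exactly those of the blob algebra. By deformation, their sufficiency reduces to a count of orbits for the sphere with two punctures.

\medskip

The two categories are defined in \S\ref{sec:notn}, and \S\ref{sec:review} recalls the sheaf theory that we use. In \S\ref{sec:braids} we express skein modules through braids, deferring one proof to the appendix. The geometry is set up in \S\ref{sec:charts}. We prove that the skein relations are necessary in \S\ref{sec:nec} and sufficient in \S\ref{sec:suff}. In \S\ref{sec:blob} we return to $b_n^x$.

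\section{Notation and the two categories}\label{sec:notn}

Let $X$ be connected of genus $g$, with canonical bundle $K$. Put $S=\{x_1,\dots,x_r\}$, $\Sigma=X\setminus S$ and $\Omega=K(S)$, and fix a local coordinate $z$ at each $x_j$. We write $X^{(n)}$ for the variety of effective divisors of degree $n$, and $u_D$ for the canonical section of $\cO(D)$.

Fix $A,\la_1,\dots,\la_r\in\kk^\times$ and put $\delta=-A^2-A^{-2}$. The parameters are \emph{regular} if $\delta\ne0$ and $\la_j^2\ne1$ for all $j$. Rotations are counterclockwise.

\begin{defn}
The objects of $\Sk$ are finite subsets of $\Sigma$, each point framed by a non-zero tangent vector. Morphisms are $\kk$-linear combinations of isotopy classes of framed unoriented tangles in $\Sigma\times[0,1]$, subject to three local relations. The half twist $\sigma$ of two strands equals $A+A^{-1}e$, where $e$ is a cap followed by a cup. A trivial loop equals $\delta$. A small flat loop around $x_j$ equals $-\la_j-\la_j^{-1}$.

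We write $\Sk\md$ for the category of linear functors from $\Sk$ to finite-dimensional vector spaces.
\end{defn}

A point of $\Bun$ is a pair $(P,\ell)$, where $\pi:P\to X$ is a $\PP^1$-bundle and $\ell_j\in P_{x_j}$. There are line bundles
\[
\cD=\det R\Gamma(X,\pi_*T_{P/X}),\qquad \cL_j=T^*_{\ell_j}(P_{x_j})
\]
on $\Bun$. A \emph{twisted} perverse sheaf is a perverse sheaf of $\kk$-vector spaces on the associated $(\C^\times)^{r+1}$-bundle, locally constant along the fibres, on which the standard generators of $\pi_1((\C^\times)^{r+1})$ act by $-A,\la_1,\dots,\la_r$. We use the classical topology and suppress the shifts that preserve perversity.

Trivialising the line bundles turns a twisted sheaf into an ordinary one. If the trivialisation of $\cD$ is changed by a function winding once along a loop, the monodromy is multiplied by $-A$. For $\cL_j$ the factor is $\la_j$.

A covector at $(P,\ell)$ is a vertical vector field $\theta$ on $P$ with values in $\Omega$, whose residue at each $x_j$ has a double zero at $\ell_j$. It is \emph{nilpotent} if its discriminant in $H^0(K\Omega)$ vanishes. For $U\subset\Bun$ open, let $\cP(U)$ be the category of twisted perverse sheaves on $U$ whose singular support consists of nilpotent covectors.

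The following notation is introduced later.
\medskip

\begin{tabular}{ll}
$\FC_n$, $\cM_n$ & framed configurations, skein local systems (\S\ref{sec:braids})\\
$f:Y_d\to U_d$ & chart of an open part of $\Bun$ (\S\ref{sec:charts})\\
$\Lambda$, $\Lambda_{k,T}$ & nilpotent cone in $T^*X^{(n)}$ and its open pieces (\S\ref{sec:charts})\\
$W_n$, $H_{k,T}$ & generic and microlocal local systems (\S\ref{sec:nec})
\end{tabular}

\section{Review of microlocal tools}\label{sec:review}

The following facts hold over any field. Except where stated, see \cite[Chapters IV--X]{KS}.

\smallskip
(M1) The singular support $\Ss(F)$ of a perverse sheaf is the support of its characteristic cycle. It contains the singular support of every subquotient. A function has no vanishing cycles at a point where its differential is not in $\Ss(F)$.

Suppose that $E,F$ are perverse, and that near a covector $\xi$ their singular supports lie in a smooth conic Lagrangian. Then $\muh(E,F)$ is a local system on this Lagrangian near $\xi$. Its stalk is $\Hom(\mu_\xi E,\mu_\xi F)$, where the microlocal stalk $\mu_\xi F$ is exact in $F$ and vanishes exactly when $\xi\notin\Ss(F)$. The formation of $\muh$ commutes with smooth pull-back.

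\smallskip
(M2) Let $f:Y\to U$ be smooth and surjective with connected fibres. Then $f^*$ is fully faithful on perverse sheaves, and its image is closed under subquotients \cite[4.2.5--4.2.6]{BBD}. A sheaf on $Y$ with singular support in $f^*T^*U$ is, locally on $Y$, a pull-back \cite[5.4.5]{KS}.

\smallskip
(M3) The Fourier--Sato transform is an exact equivalence between monodromic perverse sheaves on a complex vector bundle and on its dual. It commutes with proper direct image along the base. It sends the constant sheaf on a subbundle to the constant sheaf on the annihilator. It preserves singular supports under the standard identification $(b,\eta;\beta,\varphi)\mapsto(b,\varphi;\beta,-\eta)$ of cotangent bundles \cite[5.5.5]{KS}.

It also preserves the cohomology sheaves of $\muh$. We need this in two cases. At covectors with $\eta,\varphi\ne0$ it follows from the previous statement, since these sheaves compute morphisms in the localised categories \cite[6.1.2]{KS}. When the first argument is the constant sheaf on the zero section, it is the definition of microlocalisation.

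\smallskip
(M4) Let $G$ be perverse and smooth along the strata of a normal crossing divisor, and let $Z$ be a stratum. The iterated vanishing cycles form a local system $\mu(G)$ on the set of conormal vectors to $Z$ with no zero coordinate. Such a covector determines a nearby point off the divisor, by moving along the normal vector with the reciprocal coordinates. Let $\Psi(G)$ be the resulting pull-back of the generic local system of $G$. Let $o$ be the sign local system of the set of branches, and $m_i$ the monodromy around the $i$-th branch.

There are natural maps $\Psi(G)\otimes o\rightleftarrows\mu(G)$, and both composites are $\prod_i(m_i-1)$. If $G$ is an intermediate extension from the complement of the divisor, they identify $\mu(G)$ with the image of $\prod_i(m_i-1)$ on $\Psi(G)\otimes o$. See \cite{GGM}.

\section{Restricting skein modules to braids}\label{sec:braids}

Let $\FC_n$ be the space of framed $n$-element subsets of $\Sigma$. The \emph{double} of a framed point $(y,v)$ is the pair $y\pm i\epsilon v$, both framed by $v$, with $\epsilon>0$ small. Braids inside a disc of $X$ carry constant framings.

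\begin{defn}\label{def:M}
Let $\cM_n$ be the category of local systems of finite rank on $\FC_n$ satisfying the following.
\begin{itemize}
\item[(S1)] A full turn of one framing acts by $-A^3$.
\item[(S2)] For points in a disc of $\Sigma$, write the standard half twists as $\sigma_i=A+A^{-1}e_i$. Then $e_i^2=\delta e_i$ and $e_ie_{i\pm1}e_i=e_i$.
\item[(S3)] The loop $\tau$ of one point around $x_j$ satisfies $A^2\tau+A^{-2}\tau^{-1}=\la_j+\la_j^{-1}$.
\item[(S4)] Move a framed point along a loop avoiding $n-2$ fixed points, and double it. The resulting braid acts trivially on the image of the operator $e$ of the doubled point.
\end{itemize}
\end{defn}

By (S1), such a local system depends on the framings only through their tensor product.

\begin{lem}\label{lem:blob}
Assume \textup{(S1)--(S3)}, and consider points in a disc containing $x_j$ and no other puncture. Let $\tau$ take the first point around $x_j$, and put $e_0=\la_j-A^2\tau$. Then $e_0^2=(\la_j-\la_j^{-1})e_0$. Condition \textup{(S4)} for the loop around $x_j$ is equivalent to
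\[
e_1e_0e_1=(A^2\la_j^{-1}-A^{-2}\la_j)\,e_1 .
\]
\end{lem}

\begin{proof}
The first claim is (S3). The doubled loop is $\tau\sigma_1\tau\sigma_1^{-1}$, and $\sigma_1e_1=-A^{-3}e_1$. So (S4) reads $\sigma_1\tau e_1=-A^{-3}\tau^{-1}e_1$. Expanding $\sigma_1$ and using (S3), this becomes $e_1\tau e_1=-(\la_j+\la_j^{-1})e_1$, which is the displayed relation.
\end{proof}

Thus the braids of $m$ points near a puncture act through the blob algebra $b_m$ \cite{MS,CGM}. This algebra is free of finite rank over the ring of parameters. It contains the Temperley--Lieb algebra, and it is cellular with $m+1$ cell modules.

By (S4), the image of $e$ descends along the fibration which forgets the doubled point. This defines a \emph{truncation} functor $\cM_n\to\cM_{n-2}$. Let $\varprojlim\cM_n$ be the category of sequences $(M_n)_{n\ge0}$ together with isomorphisms from $M_{n-2}$ to the truncation of $M_n$. Such a sequence is determined by its terms for large $n$.

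\begin{prop}\label{prop:braids}
If $\delta\ne0$, restriction to braids is an equivalence $\Sk\md\simeq\varprojlim\cM_n$. This remains true if the relation at one puncture is omitted on both sides.
\end{prop}

The proof is in the appendix.

\section{Charts for $\Bun$ and the nilpotent cone}\label{sec:charts}

\subsection{The charts}
Call an integer $d$ \emph{admissible} if $d>5g$ and $d\ge2g-2+r$. From now on $d$ is admissible and
\[
n=d+2g-2+r .
\]
Let $U_d\subset\Bun$ be the open substack where every section of $P$ has self-intersection at least $-d$ and congruent to $d$ modulo $2$. These substacks cover $\Bun$. Let $Y_d$ be the stack of triples $(P,\ell,s)$, where $s$ is a section avoiding all the $\ell_j$, with normal bundle $N$ of degree $d$.

\begin{lem}\label{lem:chart}
The map $f:Y_d\to\Bun$ is smooth, with image $U_d$ and irreducible fibres.
\end{lem}

\begin{proof}
Smoothness follows from $H^1(N)=0$. Any other section $s'$ has $s\cdot s'=(d+s'^2)/2\ge0$, so the image lies in $U_d$.

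For a point of $U_d$, let $s'$ be a section of least self-intersection $-t$. Then $-g\le t\le d$ by \cite{Nag}. A section $s$ of self-intersection $d$ meets $s'$ in a divisor $B$ of degree $(d-t)/2$, and is a meromorphic section of the affine bundle $P\setminus s'$ with polar divisor $B$. The sections with poles bounded by $B$ form a torsor under $H^0$ of a line bundle of degree $(d+t)/2>2g$. This bundle has no $H^1$ and no base points. Hence the fibre of $f$ is a non-empty open subset of an affine bundle over $X^{((d-t)/2)}$.
\end{proof}

The complement $P\setminus s$ is a torsor under $N^{-1}$, trivialised over $S$ by $\ell$. So $Y_d$ is a vector bundle over the stack $\Pic^d$, with fibre $H^1(N^{-1}(-S))$. The dual bundle $Y_d^\vee$ has fibre $H^0(N\Omega)$. The complement of its zero section is $X^{(n)}$, where $N=\cO(D)\Omega^{-1}$.

The section $s$ filters $\pi_*T_{P/X}$ with quotients $N^{-1},\cO,N$. Ignoring constant lines, we get
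\begin{equation}\label{eq:lines}
f^*\cD=\langle N,N\rangle,\qquad f^*\cL_j=N_{x_j}.
\end{equation}
Here $\langle\ ,\ \rangle$ is the Deligne pairing. It is symmetric and bilinear, and $\langle\cO(D),L\rangle$ is the norm $\Nm_D(L)$. The line bundles \eqref{eq:lines} come from $\Pic^d$, so they also define a twisting on $Y_d^\vee$, and (M3) applies to twisted sheaves.

On $X^{(n)}$ we have $\cD=\Nm_D(\cO(D)\Omega^{-2})$ and $\cL_j=\cO(D)_{x_j}$. Over $\FC_n$, with framings $v_y$, we trivialise these by
\begin{equation}\label{eq:triv}
\rho(D)=\bigotimes_{y\in D}du_D(v_y)\otimes v_y^2\qquad\text{and}\qquad u_D(x_j).
\end{equation}

\subsection{The nilpotent cone}
The cotangent space of $X^{(n)}$ at $D$ is $H^0(K|_D)$. Put
\[
\Lambda=\{(D,p)\in T^*X^{(n)}\ :\ p^2=0\text{ in }H^0(K\Omega|_D)\}.
\]
A pair $(D,p)$ lies in $\Lambda$ exactly when we can write $D=2D_1+T+D_2$, with $T\subset S$ and $D_1,D_2$ effective, so that $p$ vanishes on $D_1+D_2$.

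Let $Z_{k,T}$ be the set of divisors $2D_1+T+D_2$ with $\deg D_1=k$ and with $D_1+D_2$ reduced and disjoint from $S$. Its conormal vectors are the $p$ vanishing on $D_1+D_2$. Let $\Lambda_{k,T}$ be the set of those with $dp_y\neq0$ for $y\in D_1$ and $p_{x_j}\ne0$ for $x_j\in T$. The sets $\Lambda_{k,T}$ are open in $\Lambda$, and their union is dense. Since $2k+|T|\le n$, admissibility gives
\begin{equation}\label{eq:ineq}
k\le d,\qquad k+|T|<d+r,\qquad \deg(D_1+D_2)>2g-2 .
\end{equation}

\begin{lem}\label{lem:cone}
Under the identification of \textup{(M3)}, the pull-back to $Y_d$ of the set of non-zero nilpotent covectors is $\Lambda$.
\end{lem}

\begin{proof}
Choose local affine coordinates $w$ on $P\setminus s$ which vanish at the $\ell_j$, and write $\theta=(\varphi w^2+2\alpha w+\beta)\partial_w$. Then $\varphi\in H^0(N\Omega)$, while $\alpha$ and $\beta$ are local sections of $K$ and $N^{-1}K$. Nilpotency means $\alpha^2=\varphi\beta$. If $\varphi=0$, then $\alpha=0$ and $\beta\in H^0(N^{-1}K)=0$.

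So suppose that $\varphi$ has divisor $D$. A change of the origin of $w$ alters $\alpha$ by a section of $K(-D)$. Hence $p=\alpha|_D$ is well defined, and the class of the torsor in $H^1(N^{-1}(-S))=H^1(K(-D))$ is the coboundary of $p$, up to sign. Conversely $(D,p)$ determines the torsor and $\alpha$, and $\beta=\alpha^2/\varphi$ is regular exactly when $(D,p)\in\Lambda$. This gives a bijection with $\Lambda$.

It remains to see that this is the identification of (M3), up to a constant factor which we absorb into $p$. Let $(D,p')$ be the covector given by (M3). Its restriction to the fibre of $Y_d^\vee$ is the torsor class, so $p'-p$ extends to a holomorphic differential.

Along $\Lambda_{k,T}$ the divisor of $\theta$ is $2s_0+\pi^*(D_2+T)$ for a section $s_0$. This section deforms with $P$, and contains $\ell_j$ exactly when $x_j\notin T$. Vector fields vanishing on $s_0$ are orthogonal to $\theta$ for the Killing form, so the canonical one-form vanishes along $\Lambda_{k,T}$. The canonical one-forms on the two sides of (M3) differ by the differential of the pairing of the torsor class with $\varphi$, and this pairing is zero. Thus $p'$ is conormal to $Z_{k,T}$. So $p'-p$ vanishes on $D_1+D_2$, and it is zero by \eqref{eq:ineq}. The general case follows by density.
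\end{proof}

\subsection{Comparing trivialisations}\label{ss:triv}
Put $D_0=D_2+T$. Let $\cN(D_2,T)$ be the stack of $(P,\ell,\theta)$ such that $\theta$ has divisor $2s_0+\pi^*D_0$, with $\ell_j\in s_0$ exactly when $x_j\notin T$. The leading term of $\theta$ identifies the normal bundle of $s_0$ with $N_0=\Omega(-D_0)$. So $\cN(D_2,T)$ is the stack of torsors under $N_0^{-1}(-T)$. It is the quotient of a vector space by a vector group.

On this stack $\cD=\langle N_0,N_0\rangle$. The line $\cL_j$ is the fibre at $x_j$ of $N_0^{-1}$ if $x_j\notin T$, and of $N_0$ if $x_j\in T$. Given framings of $D_2$, we trivialise these three kinds of line by
\begin{equation}\label{eq:triv0}
\rho(D_0),\qquad u_{D_0}(x_j),\qquad u'_{D_0}(x_j)^{-1}.
\end{equation}
The prime denotes $d/dz$, and the factor of $\rho(D_0)$ at $x_j\in T$ is taken to be $u'_{D_0}(x_j)\otimes(z\partial_z)^2$.

For $(D,p)\in\Lambda_{k,T}$ define tangent vectors $v_y$ at $y\in D_1$, up to sign, and numbers $v_j$ for $x_j\in T$, by
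\[
dp_y(v_y,v_y)=1,\qquad p_{x_j}(v_j\partial_z)=1 .
\]
Let $D^\epsilon\in\FC_n$ be obtained by replacing each $2y$ by the double of $(y,v_y)$, and each $x_j\in T$ by the point $z=\epsilon v_j$ framed by $\partial_z$. Up to homotopy, this is the nearby point of (M4).

\begin{lem}\label{lem:triv}
On $\Lambda_{k,T}$, in terms of \eqref{eq:lines} and up to constant factors, the trivialisations \eqref{eq:triv0} are
\[
\rho(D_0)\otimes\bigotimes_{y\in D_1}\big(du_{D_1}(v_y)\,u_{D_0}(y)\,v_y\big)^4,\qquad
u_D(x_j),\qquad v_j^2\,u'_D(x_j).
\]
Up to factors depending only on $\epsilon$, these are the limits as $\epsilon\to0$ of
\[
\rho(D^\epsilon)\prod_{x_j\in T}v_j^2,\qquad u_{D^\epsilon}(x_j),\qquad v_j\,u_{D^\epsilon}(x_j).
\]
\end{lem}

\begin{proof}
The section $s_0$ is $w=w_0=-\alpha/\varphi$, and $N=N_0^{-1}(2D_1)$. The polar part of $w_0$ is a generator $c$ of $N_0(-D_1)|_{D_1}$, with $c_y^{-1}=-du_{D_1}(v_y)u_{D_0}(y)v_y$. By bilinearity,
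\[
\langle N,N\rangle=\langle N_0,N_0\rangle\otimes\Nm_{D_1}(N_0^{-1}(D_1))^4 .
\]
We claim that the isomorphism $\langle N_0,N_0\rangle\cong\cD\cong\langle N,N\rangle$ is a constant times $\Nm(c)^{-4}$.

Both isomorphisms are defined for arbitrary effective divisors $D_1,D_0$ of the given degrees and any generator $c$, since these data determine $(P,s,s_0)$. Their ratio is an invertible algebraic function. For reduced $D_1$ it is a monomial in the $c_y$, and by symmetry it is a multiple of a power of $\Nm(c)$. The triples for $c$ and $tc$ are isomorphic by a map which scales $N^{-1}$ and $N_0$ by $t$. This map acts by $t^{-2d}$ on $\langle N,N\rangle$ and by $t^{4k-2d}$ on $\langle N_0,N_0\rangle$. So both isomorphisms have degree $-4k$ in $c$, and the ratio does not depend on $c$. It descends to the projective variety of pairs $(D_1,D_0)$, and is therefore constant.

The formula for $x_j\notin T$ follows from $N=N_0^{-1}(2D_1)$. For $x_j\in T$, compare the affine coordinates $w$ and $-1/(w-w_0)$ at $w=0$. This shows that the isomorphism $(N_0)_{x_j}\to N_{x_j}$ is multiplication by $(w_0u_{D_1}(x_j))^{-2}$. Now substitute $v_j^{-1}=-w_0u'_D(x_j)$.

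For the limits, expand $\rho(D^\epsilon)$ by bilinearity into one factor $du_y(v_y)v_y^2$ for each point and one factor $u_{y'}(y)$ for each ordered pair of points. The two points of a double contribute $du_y(v_y)^4v_y^4$, times a constant multiple of $\epsilon^2$, to leading order. Each factor linking a double to another point of $D_1+D_0$ occurs to the power shown in the statement. At $z=\epsilon v_j$ we have $\partial_z^2=(\epsilon v_j)^{-2}(z\partial_z)^2$. Finally $u_{D^\epsilon}(x_j)\sim-\epsilon v_ju'_D(x_j)$ for $x_j\in T$.
\end{proof}

\section{Necessity of the skein relations}\label{sec:nec}

\subsection{The functor $W_n$}
Let $G$ be a twisted perverse sheaf on $X^{(n)}$ with $\Ss(G)\subset\Lambda$. It is a local system on the set of reduced divisors in $\Sigma$. Pull this back to $\FC_n$, untwist it by \eqref{eq:triv}, and tensor it with the sign character of the symmetric group. Call the result $W(G)$.

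The section $\rho$ has degree $3$ in each framing, a simple zero along the discriminant, and a double pole where a point meets $S$. So $W(G)$ satisfies (S1). Moreover the monodromies of $G$ around the discriminant and around the divisor $\{D\ni x_j\}$, computed in local trivialisations on $X^{(n)}$, are
\begin{equation}\label{eq:mer}
m=A^{-1}\sigma=1+A^{-2}e,\qquad m_j=A^2\la_j^{-1}\tau .
\end{equation}

For $F\in\cP(U_d)$ let $\widehat F$ be the Fourier transform of $f^*F$. By Lemma~\ref{lem:cone}, its restriction to $X^{(n)}$ has singular support in $\Lambda$. We put $W_n(F)=W(\widehat F)$. This functor is exact.

\subsection{Test sheaves}
Consider the stack of triples $(P,\ell,C)$, where $C$ is an effective divisor on $P$ of degree one on fibres, with $C^2=2k-d$ and with $\ell_j\in C$ for $x_j\notin T$. It is proper over $\Bun$. Let $E_{k,T}$ be the middle perverse cohomology of the direct image of the constant sheaf. This is an untwisted Eisenstein sheaf in the sense of Laumon.

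Over $Y_d$ the divisor $C$ cannot contain $s$, as this would force $k-d\ge r-|T|$, contrary to \eqref{eq:ineq}. So $C$ meets $s$ in a divisor $D_1$ of degree $k$. For given $D_1$, to give $C$ is to trivialise the induced torsor under $N^{-1}(D_1+T-S)$. This bundle has negative degree. The pairs consisting of a torsor and such a $C$ therefore form the vector space
\[
\ker\big(H^1(N^{-1}(-S))\to H^1(N^{-1}(D_1+T-S))\big),
\]
of dimension $k+|T|$. Its annihilator is $H^0(N\Omega(-D_1-T))$. By (M3), the restriction of $\widehat E_{k,T}$ to $X^{(n)}$ is the direct image of the constant sheaf under the finite map
\[
X^{(k)}\times X^{(n-k-|T|)}\to X^{(n)},\qquad(D_1,D')\mapsto D_1+T+D'.
\]

For $G$ as above, restrict $\muh(\widehat E_{k,T},G)$ to $\Lambda_{k,T}$. Add framings of $D_2$, untwist by \eqref{eq:triv0}, and tensor with the sign character of the permutations of $D_2$. Call the resulting local system $H_{k,T}(G)$. Note that $H_{0,\emptyset}(G)=W(G)$.

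\begin{lem}\label{lem:H}
\textup{(i)} The microlocal stalks of $\widehat E_{k,T}$ on $\Lambda_{k,T}$ have rank one.

\textup{(ii)} A half turn of $v_y$ acts on $H_{k,T}(G)$ by $-A^4m_y$. A full turn of $v_j$ acts by $\la_j^2m_j$. Here $m_y,m_j$ are the monodromies of $\mu(G)$ in \textup{(M4)}.

\textup{(iii)} Let $\Psi$ be the pull-back of $W(G)$ under $(D,p)\mapsto D^\epsilon$, modified by a factor $A^2\la_j$ for each turn of $v_j$. There are maps $\Psi\rightleftarrows H_{k,T}(G)$ whose composites are $\prod_y(m_y-1)\prod_{x_j\in T}(m_j-1)$. If $G$ is an intermediate extension of its generic local system, then $H_{k,T}(G)$ is the image of this operator on $\Psi$.
\end{lem}

\begin{proof}
The sheaf $\widehat E_{k,T}$ is an intermediate extension on the subvariety $T+X^{(n-|T|)}$. Its generic local system is the permutation module on the $k$-element subsets of $D-T$. The image of $\prod_y(m_y-1)$ on this module is spanned by the alternating sum of the subsets containing one point of each double. So $\mu(\widehat E_{k,T})$ is $o$ tensored with the sign character of the $2k$ doubled points. This proves (i).

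The two copies of $o$ cancel in $\muh(\widehat E_{k,T},G)$, and the remaining signs are those in the definition of $W$. Now (ii) follows from the first display of Lemma~\ref{lem:triv}. Part (iii) follows from its second display and (M4).
\end{proof}

\begin{prop}\label{prop:const}
For $F\in\cP(U_d)$, the local system $H_{k,T}(\widehat F)$ is pulled back from the space of framed divisors $D_2$. If $d-2$ is admissible, then $H_{1,\emptyset}(\widehat F)$ is naturally the pull-back of $W_{n-2}(F|_{U_{d-2}})$.
\end{prop}

\begin{proof}
The part of $\Lambda_{k,T}$ with given $D_2$ is open in $\cN(D_2,T)\times_\Bun Y_d$. So it maps smoothly to $\cN(D_2,T)$. We claim that this map is onto. Its image is open and stable under scaling the torsor class, so it is enough to reach the split torsor.

For this we need a meromorphic section of $N_0^{-1}$ with $k$ simple poles and $d-k$ zeros, all away from $S+D_2$. One of the numbers $k$ and $d-k$ exceeds $2g$. Choose a general divisor of the other degree, and then a general member of the resulting very ample linear system. This proves the claim.

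By (M1) and (M3), $\muh(\widehat E_{k,T},\widehat F)$ is the pull-back of $\muh(E_{k,T},F)$. By the claim, the latter is a local system on the family of stacks $\cN(D_2,T)$. Locally in $D_2$ this family is the quotient of a vector bundle by a vector bundle. So, after untwisting by \eqref{eq:triv0}, the local system comes from the base.

The sheaf $E_{k,T}$, the stacks $\cN(D_2,T)$ and the trivialisations \eqref{eq:triv0} do not change when $(d,k)$ is replaced by $(d-2,k-1)$. This gives the last statement.
\end{proof}

\subsection{The relations}

\begin{prop}\label{prop:rel}
For $F\in\cP(U_d)$ we have $W_n(F)\in\cM_n$. If $\delta\ne0$ and $d-2$ is admissible, the truncation of $W_n(F)$ is naturally $W_{n-2}(F|_{U_{d-2}})$.
\end{prop}

\begin{proof}
Write $M=W_n(F)$. By Proposition~\ref{prop:const} and Lemma~\ref{lem:H}(ii), on every $H_{k,T}(\widehat F)$ we have
\begin{equation}\label{eq:scalar}
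m_y=-A^{-4},\qquad m_j=\la_j^{-2}.
\end{equation}
Apply Lemma~\ref{lem:H}(iii) with $k+|T|=1$. It gives $(m+A^{-4})(m-1)=0$ and $(m_j-\la_j^{-2})(m_j-1)=0$ on $M$. By \eqref{eq:mer} these are $e^2=\delta e$ and (S3).

The image of $e$ lies in the image of $H_{1,\emptyset}(\widehat F)$, so (S4) follows from Proposition~\ref{prop:const}. If $\delta\ne0$, then $m_y-1$ is invertible on $H_{1,\emptyset}(\widehat F)$. This local system is then equal to the image of $e$, which proves the statement on truncation.

The cubic relation in (S2) comes from the cusp (cf.\ \cite{MV}). Let $G$ be the intermediate extension of the generic local system of $\widehat F$. It is a subquotient of $\widehat F$, so $\Ss(G)\subset\Lambda$ on $X^{(n)}$. Take a divisor in $\Sigma$ with one triple point and no other multiple point. Near it, $G$ is pulled back from the plane of cubics $z^3+az+b$. The fibre of $\Lambda$ at this divisor is a line. So a general linear function on the plane has no vanishing cycles at the origin, and restriction of cohomology from a small ball to the Milnor fibre is bijective.

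The Milnor fibre is a disc meeting the discriminant in two points. Their meridians $\gamma_1,\gamma_2$ are the standard generators of the braid group on three strands, and they act by $1+A^{-2}e_i$. The first cohomology of the disc is represented by the cocycles $c$ of the free group on $\gamma_1,\gamma_2$ with $c(\gamma_i)\in e_iM$. Hence every such cocycle is the restriction of a cocycle of the braid group.

Take $c(\gamma_1)=x\in e_1M$ and $c(\gamma_2)=0$. The braid relation gives $x+\gamma_1\gamma_2x=\gamma_2x$. Since $e_1x=\delta x$, this says $e_1e_2x=x$. So $e_1e_2e_1=e_1$, and by symmetry $e_2e_1e_2=e_2$.
\end{proof}

\begin{prop}\label{prop:ff}
The functor $W_n$ induces a fully faithful functor on the Serre quotient $\cP(U_d)/\ker W_n$. For regular parameters $\ker W_n=0$.
\end{prop}

\begin{proof}
The intermediate extension to $Y_d^\vee$ of the generic local system of $\widehat F$ is a subquotient of $\widehat F$. By (M2) and (M3) it comes from a subquotient of $F$, which is isomorphic to $F$ in the quotient category. Intermediate extension is fully faithful, and the first claim follows.

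Let the parameters be regular and let $W_n(F)=0$. Suppose that $\widehat F$ is non-zero on $X^{(n)}$. A component of its support is the closure of some $Z_{k,T}$ with $(k,T)\ne(0,\emptyset)$. Near a general point of this component, $\widehat F$ is a local system on $Z_{k,T}$. So $\mu(\widehat F)$ is non-zero and all $m_y,m_j$ act trivially on it. This contradicts \eqref{eq:scalar}.

Thus $\widehat F$ is supported on the zero section, and $F$ is a twisted local system on the connected stack $U_d$. Let $\ell_1$ run over its fibre $\PP^1$, with the other data fixed. There $\cL_1$ has degree $-2$ and the other line bundles are trivial. As $\la_1^2\ne1$, this line carries no non-zero twisted local system. So $F=0$.
\end{proof}

\section{Sufficiency of the skein relations}\label{sec:suff}

\subsection{The local model}
An object $M$ of $\cM_n$ determines a twisted local system on the set of reduced divisors in $\Sigma$. Let $\IC(M)$ be its intermediate extension to $X^{(n)}$.

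\begin{prop}\label{prop:local}
For all parameters, $\Ss(\IC(M))\subset\Lambda$.
\end{prop}

\begin{proof}
Let $\Lambda_m\subset T^*\C^{(m)}$ be defined as $\Lambda$ was, with one puncture at $0$. By \eqref{eq:mer}, a module $L$ for the blob algebra $b_m$ with parameters $A,\la$ defines a local system on the set of reduced divisors in $\C^\times$. We first show that $\Ss(\IC(L))\subset\Lambda_m$.

\emph{Generic parameters.} Suppose that $A$ and $\la$ are multiplicatively independent. Then $b_m$ is semisimple, being a quotient of a semisimple Hecke algebra of type $B$ \cite{DJ}. It has at most $m+1$ simple modules.

Take $X=\PP^1$, $S=\{0,\infty\}$, $\la_1=\la$ and $d=n=m$. All covectors are nilpotent, since $H^0(K\Omega)=0$. For $t\in\{-m,-m+2,\dots,m\}$, consider $\PP(\cO\oplus\cO(t))$ with both $\ell_j$ on a section of self-intersection $t$. This is a point of $U_m$. Its automorphism group is an extension of $\C^\times$ by a unipotent group, and $\C^\times$ acts on $\cD,\cL_1,\cL_2$ with weights $2t,-1,-1$. So for $\la_2=A^{2t}\la^{-1}$ its orbit carries a twisted local system. Let $F_t$ be the intermediate extension.

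These parameters are regular. By Propositions~\ref{prop:rel} and~\ref{prop:ff}, $W_m(F_t)$ is a non-zero $b_m$-module. The loop $\tau$ around $\infty$ is a framed braid in $\C^\times$, so it acts through a fixed element of $b_m$. On $W_m(F_t)$ the eigenvalues of $A^2\tau$ lie in $\{(A^{2t}\la^{-1})^{\pm1}\}$. These $m+1$ sets are disjoint. Hence every simple $b_m$-module $L$ occurs in some $W_m(F_t)$. Then $\IC(L)$ is a subquotient of the restriction of $\widehat F_t$ to $\C^{(m)}$, whose singular support lies in $\Lambda_m$.

\emph{Arbitrary parameters.} Lift $A$ and $\la$ to multiplicatively independent elements of $R=\kk[[h]]$. Let $G$ be the intermediate extension, with coefficients in $R$, of the regular module of $b_m$ over $R$. It is a torsion-free perverse sheaf. So its reduction modulo $h$ is perverse, and has the same characteristic cycle as $G[h^{-1}]$. By the generic case this cycle is supported in $\Lambda_m$. The intermediate extension of the regular module over $\kk$ is a subquotient of the reduction. Every $L$ is a quotient of a free module, so the assertion holds for all $L$.

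Restricting to a neighbourhood of $m\cdot y$ with $y\ne0$ gives the same bound, at a point of $\Sigma$, for a faithful module of the Temperley--Lieb algebra.

\emph{The global case.} Near $D=\sum m_yy$, both $X^{(n)}$ and $\Lambda$ are products of these local models. By (S2) and Lemma~\ref{lem:blob}, the local monodromy of $M$ factors through a tensor product of Temperley--Lieb and blob algebras. So locally $M$ is a subquotient of a sum of copies of the outer tensor product of the faithful modules just considered. Intermediate extension commutes with outer products and preserves injections and surjections. The result follows.
\end{proof}

\begin{lem}\label{lem:trivial}
The local system $H_{k,T}(\IC(M))$ has trivial monodromy along all loops with the framed divisor $D_2$ fixed.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:H}(iii), it is the image in $M$ of the product of the operators $e$ of the doubles and the operators $m_j-1$ for $x_j\in T$. The loops in question are generated by four kinds.

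Moving one framed point $(y,v_y)$ acts trivially by (S4). A half turn of $v_y$ acts by $-A^3\sigma$, which is $1$ on the image of $e$. Exchanging two points of $D_1$ acts trivially, because $\sigma_2\sigma_1\sigma_3\sigma_2e_1e_3=e_1e_3$ in the Temperley--Lieb algebra. A turn of $v_j$ acts by $A^2\la_j\tau$, which is $1$ on the image of $m_j-1$ by (S3).
\end{proof}

\subsection{Descent}

\begin{prop}\label{prop:descent}
Let $d$ be sufficiently large. For all parameters, every $M\in\cM_n$ is isomorphic to $W_n(F)$ for some $F\in\cP(U_d)$.
\end{prop}

\begin{proof}
Let $G$ be the intermediate extension of $\IC(M)$ to $Y_d^\vee$, and let $F'$ be its inverse Fourier transform. We must show that $F'$ descends along $f$. We work on smooth charts of $\Bun$.

\emph{Step 1: $\Ss(F')$ consists of pull-backs of nilpotent covectors.}
By Proposition~\ref{prop:local} and Lemma~\ref{lem:cone}, we need only consider components of $\Ss(G)$ lying over the zero section of $Y_d^\vee$.

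A covector on $X^{(n)}$ pulled back from the Picard variety is the restriction of a holomorphic differential $\omega$. It lies in $\Lambda$ only if $\omega=0$, since $n>\deg K\Omega$. Blow up the zero section of $Y_d^\vee$. On the blow-up, the extension by zero of $\IC(M)$ is locally the product of $\IC(M)$ with a sheaf on a line. So its singular support contains no non-zero covector from the Picard variety. This property passes to proper direct images and to their perverse subquotients, and hence to $G$.

A component of $\Ss(G)$ over the zero section is the conormal variety of a subvariety of that section. By what we have just shown, this subvariety is the whole section. The component then corresponds to the zero section of $T^*Y_d$.

\emph{Step 2: the monodromy along fibres is microlocally trivial.}
By (M2), $F'$ is locally a pull-back. So a loop $\gamma$ in the fibre $Y_b=f^{-1}(b)$ gives an automorphism $\gamma_*$ of a germ of twisted perverse sheaf at $b$. We claim that the image of $\gamma_*-1$ is a local system.

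Let $\xi$ be a general point of a component of the nilpotent cone other than the zero section, lying over a point $b'$ near $b$. For suitable $(k,T)$, the sections $s$ with $(\xi,s)\in\Lambda_{k,T}$ form a dense Zariski open subset of $Y_{b'}$. Deform $\gamma$ into this subset. The action of $\gamma_*$ on $\muh(E_{k,T},-)_\xi$ is then the monodromy of $H_{k,T}(\IC(M))$ along a loop with $D_2$ fixed. It is trivial by Lemma~\ref{lem:trivial}. By (M1) and Lemma~\ref{lem:H}(i), $\xi$ is not in the singular support of the image of $\gamma_*-1$. This proves the claim.

\emph{Step 3: generation of fundamental groups.}
Let $U'\subset U_d$ be the open substack where all sections of $P$ have self-intersection at least $-2$. It is of finite type, it depends only on the parity of $d$, and its complement has codimension at least two. We claim that for $d$ large and $b\in U'$, there are finitely many loops in $Y_b$ whose deformations generate $\pi_1(Y_{b'})$ for all $b'$ near $b$.

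Compactify $Y_b$ by allowing all effective divisors on $P$ of degree one on fibres and self-intersection $d$. For $d$ large this gives a smooth projective family over $U'$, whose fibres are projective bundles over a Picard variety. The boundary consists of the divisors containing a fibre of $\pi$ and the divisors containing some $\ell_j$.

For $d$ large, vanishing on any two fibres of $\pi$, or doubly on one, imposes independent conditions. So the boundary is smooth over $U'$ at a general point of each of its components in each fibre. A general complete intersection curve in the fibre over $b$ meets the boundary transversally and only at such points. The resulting punctured curve is isotopic to all nearby such curves in nearby fibres. A general one of these carries all of $\pi_1(Y_{b'})$, by the Lefschetz theorem for quasi-projective varieties \cite{GM}. The claim follows.

\emph{Step 4: conclusion.}
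At each point over $U'$, form the sum of the images of all the $\gamma_*-1$. By Step 3 these germs glue to a subobject $L$ of $F'$ over $f^{-1}(U')$. By Step 2 it is a twisted local system.

The complement of $f^{-1}(U')$ has codimension at least two, so $L$ extends to $Y_d$ as a twisted local system. Its restriction to the complement lies in perverse degrees at most $-2$. So the map $L\to F'$ extends as well. The Fourier transform of $L$ is supported on the zero section, and $G$ has no non-zero subobject supported there. Hence $L=0$.

So $\gamma_*=1$ over $U'$. Over any other point, the image of $\gamma_*-1$ is a local system which vanishes on a dense open set, so again $\gamma_*=1$. The fibres of $f$ are connected. Transport along them is therefore a descent datum, and $F'=f^*F$. By Step 1, $F\in\cP(U_d)$.
\end{proof}

\subsection{The equivalence theorem}

\begin{thm}\label{thm:main}
Let $X$ be a compact connected Riemann surface with $r\ge1$ marked points. Let $\kk$ be any field, and let $A,\la_1,\dots,\la_r\in\kk^\times$.
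\begin{enumerate}
\item[(i)] For all sufficiently large $d$, the functor $W_n$ induces an equivalence $\cP(U_d)/\ker W_n\simeq\cM_n$.
\item[(ii)] If $A^2+A^{-2}\ne0$ and all $\la_j^2\ne1$, there is an equivalence of abelian categories
\[
\cP(\Bun)\simeq\Sk\md .
\]
For every admissible $d$, the module attached to $F$ has value $W_n(F|_{U_d})$ on $n=d+2g-2+r$ points.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is Propositions~\ref{prop:rel}, \ref{prop:ff} and~\ref{prop:descent}. For regular parameters the kernel is zero, and by Proposition~\ref{prop:rel} restriction from $U_d$ to $U_{d-2}$ corresponds to truncation. Since the $U_d$ cover $\Bun$, we get $\cP(\Bun)\simeq\varprojlim\cM_n$. Now apply Proposition~\ref{prop:braids}.
\end{proof}

\begin{cor}\label{cor:cc}
For regular parameters, $\cP(\Bun)$ is independent, up to equivalence, of the complex structure on $(X,S)$ and of the choice between $\la_j$ and $\la_j^{-1}$. The multiplicity of the component given by $\Lambda_{k,T}$ in the characteristic cycle of $F$ is the rank on $W_n(F)$ of a product of $k$ operators $e$ and one blob for each $x_j\in T$, all on disjoint sets of strands.
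\end{cor}

\begin{proof}
The first statement is clear for $\Sk$. The second is Lemma~\ref{lem:H}(iii), since $\widehat F$ is an intermediate extension by Proposition~\ref{prop:ff} and its proof.
\end{proof}

\section{Cell modules of $b_n^x$ as standard sheaves}\label{sec:blob}

\subsection{Parameters}
Let $X=\PP^1$ and $(x_1,x_2,x_3)=(0,1,\infty)$. Let $n\ge2$, so that $d=n-1$ is admissible. All covectors are nilpotent, since $H^0(K\Omega)=0$. Put $q=-A^{-2}$, so that $\delta=q+q^{-1}$, and
\[
\delta_L=\la_1-\la_1^{-1},\quad \kappa_L=q\la_1-(q\la_1)^{-1},\quad
\delta_R=\la_2-\la_2^{-1},\quad \kappa_R=q\la_2-(q\la_2)^{-1}.
\]
For $q^2\ne1$, writing $\la_j=q^{w_j}$ and dividing the blob generators by $q-q^{-1}$ gives the parameterisation GMP1 of \cite{KMP}.

We assume that these five parameters and $\kappa_{LR}$ are non-zero. Then $b_n^x$ is quasi-hereditary \cite{GMP1}. By \cite{GMP2} it is presented by generators $e_0,\dots,e_n$, the blob relations at each end, $e_0e_n=e_ne_0$, and
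\[
IJI=\kappa_{LR}I,\qquad JIJ=\kappa_{LR}J,\qquad\text{where }I=\prod_{i\text{ odd}}e_i,\quad J=\prod_{i\text{ even}}e_i .
\]

Place $n$ points on the interval $(0,1)$, and let $\tau_j$ be a loop of one point around $x_j$, as in (S3). We use the first point for $\tau_1$ and the last for $\tau_2$. The braid group of $\C\setminus\{0,1\}$ is the Artin group of type $\tilde C_n$ on $\tau_1,\sigma_1,\dots,\sigma_{n-1},\tau_2$. We match generators by
\[
e_0=\la_1-A^2\tau_1,\qquad \sigma_i=A+A^{-1}e_i,\qquad e_n=\la_2-A^2\tau_2 .
\]
Using (S1), this defines an element $\zeta=A^2\tau_3+A^{-2}\tau_3^{-1}$ of $b_n^x$. Put
\[
\kappa(\la_3)=\la_3+\la_3^{-1}+
\begin{cases}q\la_1\la_2+(q\la_1\la_2)^{-1}&n\text{ even},\\
-\la_1\la_2^{-1}-\la_1^{-1}\la_2&n\text{ odd}.\end{cases}
\]
For $\la_3=(-1)^{n-1}q^\vartheta$, the number $\kappa(\la_3)/(q-q^{-1})^2$ is the parameter $b$ of de Gier and Nichols \cite{dGN}, as written in \cite[\S3.2]{KMP} with $\vartheta$ for their $\theta$.

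\begin{lem}\label{lem:pants}
\textup{(i)} The element $\zeta$ is central. A finite-dimensional $b_n^x$-module on which it acts by $\la_3+\la_3^{-1}$ is the value on $n$ points of an $\Sk$-module.

\textup{(ii)} The value on $n$ points of any $\Sk$-module satisfies the relations of $b_n^x$, with $\kappa(\la_3)$ in place of $\kappa_{LR}$.
\end{lem}

\begin{proof}
(i) A $b_n^x$-module $M$ satisfies Definition~\ref{def:M}, except for (S3) at $\infty$. Indeed, (S4) need only be checked for a turn of the framing and for loops around one strand, around $0$ and around $1$. These cases follow from the Temperley--Lieb relations and Lemma~\ref{lem:blob}.

Deleting a cup and a cap from diagrams gives $e_2b_{n+2}^xe_2\cong b_n^x$, and $N\mapsto e_2N$ is the truncation functor. Inducing $M$ repeatedly along these isomorphisms gives a compatible sequence. By Proposition~\ref{prop:braids}, this is a module over the skein category with no relation at $\infty$, and it is generated by $M$. The small loop around $\infty$ commutes with all tangles and acts on $M$ as $-\zeta$. Both claims follow.

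(ii) Only the relations for $I$ and $J$ need proof. Straightening zigzags reduces them to $n=1$ and $n=2$. Note that $A^2\tau_1e_0=\la_1^{-1}e_0$ and $e_0=A^{-2}\tau_1^{-1}-\la_1^{-1}$, and likewise at the other end.

For $n=1$ we have $A^2\tau_3=(A^4\tau_1\tau_2)^{-1}$, up to conjugacy. Here the framings at $\infty$ and in $\C$ differ by two turns. Multiplying (S3) at $\infty$ by $J$ on both sides gives $\delta_LJIJ=\kappa(\la_3)J^2$. The relation for $IJI$ follows in the same way.

For $n=2$ we have $I=e_1$ and $J=(A^{-2}\tau_1^{-1}-\la_1^{-1})(\la_2-A^2\tau_2)$. Closing $\tau_1^{-1}$, $\tau_2$ and $\tau_1^{-1}\tau_2$ by a cup and a cap gives the three small loops around the punctures. Hence $IJI=\kappa(\la_3)I$.

Finally, $A^2\tau_3$ is conjugate to $B^{-1}$, where $B=A^4\tau_2\sigma_1\tau_1\sigma_1$. Expanding $\sigma_1^{\pm1}$ gives
\[
JB^{\pm1}J=(A^2\la_1^{-1}\la_2^{-1})^{\pm1}J^2\mp\la_2^{\mp1}\delta_L\,JIJ .
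\]
Add these two equations, and use (S3) and $J^2=\delta_L\delta_RJ$. This gives $JIJ=\kappa(\la_3)J$.
\end{proof}

\subsection{Orbits and labels}
Forget $\ell_3$ for the moment. Every triple $(P,\ell_1,\ell_2)$ is isomorphic to one given by a label $\nu=(m,\ee_1,\ee_2)$, as follows. The surface is $\PP(\cO\oplus\cO(m))$, with disjoint sections $s_+$ and $s_-$ of self-intersection $-m$ and $m$, and $\ell_j\in s_{\ee_j}$. Put $|\nu|=m+\frac12(\ee_1+\ee_2)$.

For $U_{n-1}$ we need the labels with $m\le n-1$, $m\equiv n-1\pmod 2$ and $|\nu|\ge0$. The orbit $\nu$ has codimension $|\nu|$. The labels with $|\nu|\ge1$ name distinct orbits, and they are exactly the labels of the cell modules $W^{n,m}_{\ee_1,\ee_2}$ of \cite{KMP}. The two labels with $|\nu|=0$ both name the open orbit, which we match with the cell module $W^n(b)$. Write $W_\nu$ for these cell modules and $L_\nu$ for their simple heads.

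If $|\nu|\ge1$, there are two orbits $(\nu,\ee_3)$ of $\Bun$ over $\nu$, represented by $\ell_3\in s_{\ee_3}$. Each has as automorphism group an extension of $\C^\times$ by a unipotent group. The weights on $\cD$ and $\cL_j$ are $2m$ and $\ee_j$. So $(\nu,\ee_3)$ carries a non-zero twisted local system exactly when
\begin{equation}\label{eq:link}
A^{2m}\la_1^{\ee_1}\la_2^{\ee_2}\la_3^{\ee_3}=1 .
\end{equation}
Over the open orbit there are three orbits. One is open with trivial automorphism group. The other two are the orbits $(\nu,+)$ with $|\nu|=0$, and they can satisfy \eqref{eq:link} only if $\kappa(\la_3)=0$.

For an orbit $O$ carrying a twisted local system of rank one, let $\IC(O)$ be its intermediate extension to $U_{n-1}$. Let $\Delta(O)$ be the zeroth perverse cohomology of its extension by zero.

\begin{thm}\label{thm:blob}
Let $\la_3^2\ne1$, and let $\mathcal C$ be the category of finite-dimensional $b_n^x$-modules on which $\zeta$ acts by $\la_3+\la_3^{-1}$.
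\begin{enumerate}
\item[(i)] If $\kappa_{LR}=\kappa(\la_3)$, then $W_n$ is an equivalence from the category of all twisted perverse sheaves on $U_{n-1}$ to $\mathcal C$. Otherwise it is an equivalence from the subcategory of sheaves vanishing over the open orbit to $\mathcal C$.
\item[(ii)] For $|\nu|\ge1$, the module $W_\nu$ lies in $\mathcal C$ exactly when \eqref{eq:link} holds for one sign $\ee_3$. In that case put $O_\nu=(\nu,\ee_3)$. The module $W^n(b)$ lies in $\mathcal C$ exactly when $\kappa_{LR}=\kappa(\la_3)$, and for it we let $O_\nu$ be the open orbit of $U_{n-1}$.
\item[(iii)] For these labels, $W_\nu\cong W_n(\Delta(O_\nu))$ and $L_\nu\cong W_n(\IC(O_\nu))$. In particular
\[
[W_\nu:L_{\nu'}]=[\Delta(O_\nu):\IC(O_{\nu'})].
\]
\end{enumerate}
\end{thm}

\begin{proof}
The parameters are regular, so $W_n$ is fully faithful. Every twisted perverse sheaf on $U_{n-1}$ extends to $\Bun$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:pants}, the image of $W_n$ contains $\mathcal C$, and equals it if $\kappa_{LR}=\kappa(\la_3)$. Otherwise $\mathcal C$ is the part of the image killed by $I$ and $J$.

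For a label $\nu$ put $k=(n-1-m)/2$ and $T=\{x_j:j\le2,\ \ee_j=-\}$. Let $e_\nu$ be the product of generators described in Corollary~\ref{cor:cc}. For $|\nu|=0$ we get $I$ and $J$. The stack $\cN(D_2,T)$ lies over the single orbit $(\nu,+)$, because $H^1(\cO(m-|T|))=0$. So $e_\nu W_n(F)\ne0$ exactly when $\Ss(F)$ contains the conormal variety of $(\nu,+)$. In particular this forces $F$ to be non-zero over $\nu$.

Conversely, let $\nu$ have least codimension among the orbits over which $F$ is non-zero. On the line $\PP^1$ of positions of $\ell_3$, the sheaf $F$ is not a local system, since $\la_3^2\ne1$. So it is singular at a point fixed by the automorphism group of $\nu$. It follows that $e_\nu W_n(F)\ne0$, for one of the two labels if $\nu$ is open. This completes the proof of (i).

Let $\cP_\nu$ be the category of sheaves supported over $\nu$ and the orbits of larger codimension. We have shown that it corresponds to the modules killed by $e_{\nu'}$ for all other orbits $\nu'$ with $|\nu'|\le|\nu|$. The elements $e_{\nu'}$ generate the cell ideals of $b_n^x$. So among the $b_n^x$-modules killed by these elements, $L_\nu$ is the only simple module not killed by $e_\nu$, and $W_\nu$ is its projective cover. The element $\zeta$ acts on $W_\nu$ by a scalar, as $W_\nu$ has only scalar endomorphisms.

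On the other side, the simple objects of $\cP_\nu$ which are non-zero over $\nu$ are the sheaves $\IC(O)$ with $O$ over $\nu$. There is at most one. For $|\nu|\ge1$ this is because $\la_3^2\ne1$. The open orbit matters only when $\kappa(\la_3)=\kappa_{LR}$, and then it is because $\kappa(\la_3)\neq0$. This gives (ii) and identifies $L_\nu$.

Finally, $O_\nu$ is open in the support of any object of $\cP_\nu$ that is non-zero on it. So $\Hom(\Delta(O_\nu),-)$ is the stalk functor at $O_\nu$, and it is exact on $\cP_\nu$. Thus $\Delta(O_\nu)$ is the projective cover of $\IC(O_\nu)$ in $\cP_\nu$. This proves (iii).
\end{proof}

In the exponents of \cite{KMP}, equation \eqref{eq:link} reads $q^{\pm\vartheta}=q^{-m+\ee_1w_1+\ee_2w_2}$. Two labels satisfy it for the same $\vartheta$ exactly when they satisfy one of the block equations of \cite[\S8.3]{KMP}.

\appendix
\section{Reduction to braids}

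\begin{proof}[Proof of Proposition~\ref{prop:braids}]
Consider first an $\Sk$-module. It satisfies (S1) and (S2) by the Kauffman relations, and (S4) by isotopy. The calculation in Lemma~\ref{lem:blob}, applied to a cup, shows that $A^2\tau+A^{-2}\tau^{-1}$ is minus the small loop around $x_j$. This gives (S3). A cup identifies $M_{n-2}$ with the image of $e$ in $M_n$, with inverse $\delta^{-1}$ times the cap.

Conversely, let $(M_n)$ be a compatible sequence. For $D\in\FC_{n-2}$ and a framed point $y$ outside $D$, we are given an isomorphism $\cup_y$ from $M_{n-2}(D)$ onto the image of the operator $e_y$ of the double of $y$. It is locally constant in $(D,y)$. Put $\cap_y=\cup_y^{-1}e_y$. Then $\cup_y\cap_y=e_y$ and $\cap_y\cup_y=\delta$.

Put a tangle in Morse position, with horizontal framings. It is then a composite of framed braids, cups and caps, and so it defines a linear map. By general position, two such presentations of isotopic tangles differ by the following four moves.

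\emph{Isotopy through Morse positions.} The map is unchanged, by local constancy.

\emph{Sliding a half twist of the framing over a cup or cap.} This changes the map by $-A^3\sigma$, and $-A^3\sigma e=e=-A^3e\sigma$.

\emph{Exchanging the heights of two critical points.} The map $\cup_y\cup_{y'}$ is locally constant in the ordered pair $(y,y')$. The braid exchanging the two doubles acts trivially on its image, since $\sigma_2\sigma_1\sigma_3\sigma_2e_1e_3=e_1e_3$. Hence $\cup_y\cup_{y'}=\cup_{y'}\cup_y$. Also $\cup_y$ commutes with $e_{y'}$, being a map of local systems. The relations involving caps follow.

\emph{Creating or cancelling a zigzag.} Take three points in a disc. By local constancy, the cup on the points $2,3$ is $\sigma_1\sigma_2$ times the cup on the points $1,2$. Since $\sigma_1\sigma_2e_1=e_2e_1$, we get $\cup_{23}=e_2\cup_{12}=\cup_{23}\cap_{23}\cup_{12}$. Hence $\cap_{23}\cup_{12}=1$. The other zigzag is symmetric.

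So we have a functor on tangles. The Kauffman relations hold by construction. The small loop around $x_j$ is $\cap\,\tau\,\cup$, which equals $-\la_j-\la_j^{-1}$ by the proof of Lemma~\ref{lem:blob}. The two constructions are mutually inverse. A family of maps commuting with braids and cups also commutes with caps, so morphisms correspond as well. The relation at each puncture was matched separately, so it may be omitted on both sides.
\end{proof}

\end{document}
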